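\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{th:main}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\co}{\operatorname{co}}

\begin{document}

\title{A Topological Birch Theorem for Many Parts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A continuous map from a simplex to $\R^d$ has an $r$-{\em fold Tverberg point} if the images of some $r$ pairwise disjoint faces have a point in common.

Blagojevi\'c, Frick and Ziegler conjectured that such a point exists as soon as the simplex has $r(d+1)$ vertices. This topological version of Birch's theorem is known when $r$ or $r+1$ is a prime power and when $2r+1$ is a prime. We prove it, in every dimension $d$, for all $r$ that are large enough with respect to $d$.

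The proof uses no group action. Its last step absorbs leftover elements into a reservoir, as does the argument by which Costa and Della Fiore removed a primality assumption from a sequencing problem in groups.
\end{abstract}

\section{Introduction}
Let $\Delta_N$ be the simplex with $N+1$ vertices. An $r$-{\em fold Tverberg point} of a continuous map $f:\Delta_N\to\R^d$ is a point that lies in the images of $r$ pairwise disjoint faces. We write $N_r(d)$ for the least $N$ such that every continuous map $\Delta_N\to\R^d$ has one.

The study of these points began with Birch \cite{Birch}, who showed that any $3r$ points of the plane can be split into $r$ triangles with a common point. Tverberg \cite{Tverberg} proved that, for affine maps, the exact threshold is $N=(r-1)(d+1)$. If $r$ is a prime power, the same holds for continuous maps (see \cite{BSS,Oz,Vol}). For every other $r$ it fails in high dimensions: counterexamples were derived in \cite{Frick,BFZ} from the work of \"Ozaydin \cite{Oz} and of Mabillard and Wagner \cite{MW}, and they were strengthened in \cite{AMSW,AKS}.

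This leaves the problem of bounding $N_r(d)$ from above for general $r$. As part of Conjecture 5.5 of \cite{BFZ}, Blagojevi\'c, Frick and Ziegler proposed that Birch's number of vertices always suffices, that is,
\begin{equation}\label{eq:birch}
N_r(d)\leq r(d+1)-1;
\end{equation}
see also the survey \cite{BS}. Frick and Sober\'on \cite{FS} announced a proof of \eqref{eq:birch}, but they later reported a gap in it. The following cases, presented in Section 3 of their paper, are not affected.

\begin{thm}[\cite{FS}]\label{th:known}
Inequality \eqref{eq:birch} holds if $r$ or $r+1$ is a prime power, and it holds if $2r+1$ is a prime.
\end{thm}

These values of $r$ have density zero. For the remaining ones, the bounds in the literature come from replacing $r$ by a larger integer of a suitable form. Our result removes the arithmetic assumption, apart from finitely many $r$ in each dimension.

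\begin{thm}\label{th:main}
For every $d\geq1$ there is an integer $r_0(d)$ such that, if $r\geq r_0(d)$, every continuous map $f:\Delta_{r(d+1)-1}\to\R^d$ has an $r$-fold Tverberg point.
\end{thm}

Hence $(r-1)(d+1)\leq N_r(d)\leq (r-1)(d+1)+d$ for all $r\geq r_0(d)$. We do not estimate $r_0(d)$, we do not settle \eqref{eq:birch} below it, and we make no claim on whether \eqref{eq:birch} is sharp.

We take the idea of absorbing leftover elements into a reservoir from Costa and Della Fiore \cite{CD}. In the problem of weak sequenceability, the polynomial method had given results for groups whose order is a small multiple of a prime. They reached all groups, for large sets, in three moves: a Ramsey argument provides a homogeneous subset, almost everything else is arranged greedily, and a random choice merges the few remaining elements with the subset that was kept aside. Here the elements are the vertices of the simplex, and they must be grouped into $d$-faces that cover one point. We need homogeneous sets of linear size, and we obtain them by a pigeonhole argument. Moreover, the point to be covered is not known in advance, and finding it requires a new topological statement.

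Some further ideas are borrowed. Viewing the faces that cover a point as a cocycle that varies with the point goes back to Gromov \cite{Gromov}. The slack coordinates in Proposition \ref{crossing} are in the style of Scarf \cite{Scarf}. The last step is an instance of the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, and the use of lattices to control divisibility follows Keevash and Mycroft \cite{KM} and Han \cite{Han}.

Section 2 contains the topology. There we solve a model of the problem in which the vertices carry boundedly many labels, first fractionally and then in integers. In Section 3 we prove the Ramsey-type proposition that produces the labels, we turn a solution of the model into a true partition, and we deduce Theorem \ref{th:main}. In what follows $k=d+1$, and $\one_A$ is the indicator vector of a set $A$.

\section{Topological Method and Odd Faces}
Let $K$ be a finite simplicial complex with vertex set $\Lambda$, realized in $\R^\Lambda$ by placing each vertex $u$ at the unit vector $e_u$. A {\em cocycle} is a family $\Phi$ of $k$-element faces, called the {\em odd} faces, such that every $(k+1)$-element face contains an even number of them. Given a continuous map $\mu:S^d\to K$, we denote by $\Phi(\mu)\in\Z_2$ the value of the cohomology class of $\Phi$ on $\mu$. It depends only on the homotopy class of $\mu$. If $\mu$ is simplicial, it is the parity of the number of $d$-simplices mapped onto odd faces.

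Two odd faces are {\em adjacent} if their union is a face with $k+1$ elements. Paths and connectedness in $\Phi$ refer to this relation. For $c>0$, we call a system of nonnegative weights $(a_\tau)_{\tau\in\Phi}$ {\em $c$-connected} if there is a nonempty connected family $\mathcal R\subseteq\Phi$ such that:
\begin{itemize}
\item $a_\tau\geq c$ for every $\tau\in\mathcal R$;
\item every odd face of positive weight belongs to $\mathcal R$ or is adjacent to a member of $\mathcal R$.
\end{itemize}

\begin{prop}\label{crossing}
Suppose that the faces of $K$ have at most $t$ elements, and set $m=2^t$. If $\Phi(\mu)=1$, then there are a point $y\in S^d$ and $\frac1{2m^2}$-connected weights $(a_\tau)$, with sum $1$, such that
$$k\,\mu(y)=\sum_{\tau\in\Phi}a_\tau\one_\tau.$$
\end{prop}
\begin{proof}
Consider the pairs $(F,\psi)$, where $F$ is a face of $K$ and $\psi$ is a connected component of the family of odd faces contained in $F$. We order these pairs by inclusion in both entries, and we let $Z$ be the simplicial complex of their chains. A continuous map $g:Z\to K$ is {\em admissible} if it sends each chain into the largest face $F$ occurring in it. We first show that every admissible map meets $\mu$, and then we choose a convenient one.

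\medskip
STEP 1. {\em If $g$ is admissible, then $g(Z)\cap\mu(S^d)\neq\emptyset$.}

Take faces $F_0\subset F_1\subset\cdots\subset F_h$ of $K$, where $h\geq0$, $|F_i|=k+i$ and $F_0$ is odd. Let $\psi_i$ be the component in $F_i$ that contains $F_0$. We form the abstract simplex whose vertices are the pairs $(F_i,\psi_i)$ and the elements of $\Lambda\setminus F_h$. It has $|\Lambda|-d$ vertices. Let $Y$ be the sum modulo $2$ of all these simplices. The infinite cone over $Y$ is a chain of dimension $|\Lambda|-d$, which we map to $\R^\Lambda$ by
$$G\Big(c_0z+\sum_u c_uu\Big)=c_0\,g(z)-\sum_u c_ue_u\qquad(z\in Z,\ c_0\geq 0,\ c_u\geq0).$$
The two terms on the right have disjoint supports. So the positive part of the image is $c_0g(z)$, and its $\ell^1$-norm is $c_0+\sum c_u$. In particular $G$ is proper.

We claim that $G$ sends the cone over $\partial Y$ outside the open set
$$O=\big\{p\in\R^\Lambda:\ \max_u p_u>0\ \text{ and }\ \{u:p_u\geq0\}\text{ is a face of }K\big\}.$$
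Indeed, the following facets cancel in $\partial Y$.
\begin{itemize}
\item Those that omit $(F_i,\psi_i)$ with $0<i<h$, because there are two sets strictly between $F_{i-1}$ and $F_{i+1}$.
\item Those that omit $(F_0,\psi_0)$ with $h\geq1$. Here $F_1$ contains an even number of odd faces, and these are pairwise adjacent, so they all determine the same $\psi_1,\ldots,\psi_h$.
\item Those that omit an element $u$ such that $F_h\cup\{u\}$ is a face. These are in bijection with, and equal to, the facets that omit the last pair of a chain with at least two pairs.
\end{itemize}
Any other facet either omits its only pair, or omits an element $u$ such that $F_h\cup\{u\}$ is not a face. In the first case its image has no positive coordinate. In the second case its image is nonnegative on $F_h\cup\{u\}$. This proves the claim.

For $0<\eta<1/t$ we have $K-\eta\one_\Lambda\subseteq O$. Therefore the intersection number modulo $2$ of $G$ with the $d$-cycle $\mu-\eta\one_\Lambda$ is defined. It does not change under a homotopy of $\mu$ in $K$, nor under a homotopy of $g$ through admissible maps. Any two admissible maps are joined by a linear homotopy. So, to compute this number, we may assume that $\mu$ is simplicial and that $g$ is affine on each simplex and sends $(F,\psi)$ to the barycentre of $F$.

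In this situation a point of the cycle has at most $k$ nonnegative coordinates, so it misses all cones with $h\geq 1$. The cone with $h=0$ given by an odd face $\tau$ is mapped onto the set of vectors that are constant and nonnegative on $\tau$ and nonpositive elsewhere. The cycle crosses it once, transversally, for each $d$-simplex mapped onto $\tau$, and meets it nowhere else. Thus the intersection number is $\Phi(\mu)=1$.

Returning to the given $\mu$ and $g$, we find $y$ and $z$ such that the positive part of $\mu(y)-\eta\one_\Lambda$ is a multiple of $g(z)$. Step 1 follows by compactness, letting $\eta\to0$.

\medskip
STEP 2. {\em The choice of $g$.}

For a point $z=\sum_i\theta_i(F_i,\psi_i)$ of $Z$ and for $\tau\in\Phi$, let $\alpha_\tau(z)$ be the sum of the $\theta_i$ such that $\tau\in\psi_i$. We set
$$b_\tau(z)=\max\Big(\min\big\{\alpha_{\tau_0}(z)-\tfrac12,\ \alpha_{\tau_1}(z),\ldots,\alpha_{\tau_j}(z)\big\}-\frac{j}{4m}\Big),$$
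where the maximum is over all paths $\tau_0,\ldots,\tau_j=\tau$ in $\Phi$, with $j\geq0$. These functions are continuous, and $b_\tau\leq\min\{\alpha_\tau,\frac12\}$.

Fix $z$. Since the $\psi_i$ are nested, the family $\mathcal R_0=\{\tau:\alpha_\tau\geq\frac12\}$ is one of them. Hence it is connected, it has at most $m$ members, and one of them has $\alpha_\tau=1$. Paths in $\mathcal R_0$ starting from this member show that $b_\tau\geq\frac14$ on $\mathcal R_0$. Let $\mathcal R$ be the component of $\{\tau:b_\tau\geq\frac1{4m}\}$ that contains $\mathcal R_0$.

Suppose that $b_\tau>0$, and let $\tau_0,\ldots,\tau_j$ be a path attaining the maximum. Then $\tau_0\in\mathcal R_0$, and the initial segments of the path give $b_{\tau_i}>\frac1{4m}$ for $i<j$. So $\tau$ belongs to $\mathcal R$ or is adjacent to one of its members.

Let $a_\tau(z)$ be the numbers $\max\{b_\tau(z),0\}$ divided by their sum, which lies between $\frac14$ and $\frac m2$. We have shown that these weights are $\frac1{2m^2}$-connected. Since $a_\tau>0$ implies $\alpha_\tau>0$, the map
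$$g(z)=\frac1k\sum_\tau a_\tau(z)\one_\tau$$
is admissible, and Step 1 concludes the proof.
\end{proof}

Connected weights are useful because they can be rounded with no error.

\begin{prop}\label{rounding}
Given $k$, $t$ and $c>0$, the following holds for all large $r$. Let $S$ be a face of $K$ with at most $t$ elements and let $V$ be a set of size $kr$. Suppose that probability vectors $p_v\in\R^S$, for $v\in V$, satisfy
$$\sum_{v\in V}p_v=r\sum_{\tau\in\Phi}a_\tau\one_\tau$$
for some $c$-connected weights with sum $1$. Then there are a map $\lambda:V\to S$, with $p_v(\lambda(v))>0$ for all $v$, and a partition of $V$ into sets that $\lambda$ maps bijectively onto odd faces.
\end{prop}
\begin{proof}
All faces of positive weight lie in $S$. Let $\mathcal R$ be the connected family in the definition, and let $\mathcal L$ consist of the other faces of positive weight. Consider the equivalence relation on $S$ generated by the pairs $\{u,u'\}$ that are the symmetric difference of two adjacent members of $\mathcal R$. Let $\pi$ be the linear map that adds up the coordinates of a vector of $\R^S$ over each class.

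Since $\mathcal R$ is connected, $\pi(\one_\tau)$ is the same integer vector $\mathbf b$ for all $\tau\in\mathcal R$. The integer kernel of $\pi$ is generated by the differences $\one_\tau-\one_{\tau'}$ of adjacent members of $\mathcal R$. Consequently:
\begin{itemize}
\item[$(*)$] every $z\in\Z^S$ with $\pi(z)\in\Z\mathbf b$ is an integer combination of the $\one_\tau$ with $\tau\in\mathcal R$.
\end{itemize}

Each $\tau\in\mathcal L$ is obtained from a member of $\mathcal R$ by removing an element $u_\tau$ and adding an element $u'_\tau$. Setting $q=\sum_vp_v$, we get
\begin{equation}\label{eq:flow}
\pi(q)=r\mathbf b+\sum_{\tau\in\mathcal L}ra_\tau\,\pi(e_{u'_\tau}-e_{u_\tau}).
\end{equation}
We read this as a flow in a network. Each $v\in V$ supplies one unit and sends $p_v(u)$ to $u\in S$. Each $u$ sends $q(u)$ to its class. For each $\tau\in\mathcal L$, the class of $u'_\tau$ sends $ra_\tau$ to the class of $u_\tau$. By \eqref{eq:flow}, the demands of the classes are the entries of $r\mathbf b$.

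Supplies and demands are integers. By the integrality theorem for flows, we can round the value on every arc up or down and still have a flow. This gives a map $\lambda$ with $p_v(\lambda(v))>0$, the vector $q'=\sum_ve_{\lambda(v)}$, and integers $n_\tau\geq0$ for $\tau\in\mathcal L$. They satisfy \eqref{eq:flow} with $q'$ and $n_\tau$ in place of $q$ and $ra_\tau$. So the vector
$$z=q'-\sum_{\tau\in\mathcal L}n_\tau\one_\tau-\sum_{\tau\in\mathcal R}\lfloor ra_\tau\rfloor\one_\tau$$
has $\pi(z)\in\Z\mathbf b$, and its entries are at most $2^t+1$ in absolute value.

Up to relabelling there are finitely many possibilities for $\mathcal R$ and $z$. Hence $(*)$ expresses $z$ with coefficients bounded in terms of $t$. Since $ra_\tau\geq rc$ on $\mathcal R$, for large $r$ we conclude that $q'$ is a nonnegative integer combination of indicator vectors of odd faces. This yields the required partition.
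\end{proof}

\section{A Ramsey-Type and Probabilistic Argument}
We will use two known results. The first is the Lov\'asz Local Lemma (see \cite{AS}), and the second is the fractional form of the Frankl--R\"odl--Pippenger theorem (see Kahn \cite{Kahn}).

\begin{thm}\label{LLL}
Consider finitely many events, each of probability at most $\frac1{3(\kappa+1)}$ and each mutually independent of all but at most $\kappa$ of the others. With positive probability none of them occurs.
\end{thm}

\begin{thm}\label{nibble}
For every $k$ and $\eta>0$ there is $\xi>0$ with the following property. Give nonnegative weights to the edges of a $k$-uniform hypergraph, so that the edges through any vertex weigh at most $1$ in total and the edges through any two distinct vertices weigh at most $\xi$. Then there is a matching whose size is at least $1-\eta$ times the total weight.
\end{thm}

Let $H$ be a $k$-uniform hypergraph on a set $V$ of size $n$. Its {\em tiles} are its edges and the singletons of $V$. A {\em tiling} is a nonnegative function $\nu$ on the tiles such that the tiles through each vertex have total weight $1$. We denote by $\ell(\nu)$ the total weight of the singletons divided by $n$, and by $\co(\nu)$ the largest total weight of the edges through two distinct vertices. The {\em cost} of $\nu$ is
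$$\ell(\nu)+\sqrt n\,\co(\nu).$$
This is a convex function of $\nu$, and its minimum is at most $1$. A {\em $\nu$-random tile} is chosen with probability proportional to its weight. The total weight $W$ of a tiling lies between $n/k$ and $n$, and a $\nu$-random tile contains any given vertex with probability $1/W\leq k/n$.

We say that $H$ has the {\em exchange property} if, for every edge $E$ and every $v\notin E$, there is $u\in E$ such that $(E\setminus\{u\})\cup\{v\}$ is an edge. We fix one such $u$ and call it the vertex that $v$ {\em releases} from $E$. By convention, $v$ releases $u$ from the singleton $\{u\}$, and $v$ releases itself from any tile that contains it.

For each such $H$ we also fix a tiling $\nu_H$ of minimum cost. It defines a random walk on $V$: from $v$, pick a $\nu_H$-random tile and move to the vertex that $v$ releases from it. The transition matrix $P_H$ of this walk has all entries at most $k/n$.

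The Ramsey-type statement we need is that, after three steps, there are only boundedly many essentially different starting points.

\begin{prop}\label{cores}
For every $k$ there is $s=s(k)$ such that the following holds. If $H$ has the exchange property, then there are a partition $V=V_1\cup\cdots\cup V_s$, with empty parts allowed, and sets $C_1,\ldots,C_s\subseteq V$ of size at least $\frac n{2k}$, such that
$$P_H^3(v,u)\geq\frac1{4n}\qquad\text{for all }j,\ v\in V_j\text{ and }u\in C_j.$$
\end{prop}
\begin{proof}
Write $P=P_H$ and use Euclidean norms. The rows of $P$ have norm at most $\sqrt{k/n}$ and its columns have norm at most $k/\sqrt n$. The squares of its singular values thus add up to at most $k$, and at most $256k^4$ of these values exceed $1/(16k^{3/2})$.

Each row of $P^2$ is a row of $P$ multiplied by $P$. Hence it has norm at most $k/\sqrt n$, and it is within distance $1/(16k\sqrt n)$ of its projection to a fixed subspace of dimension at most $256k^4$. The ball of radius $k/\sqrt n$ in this subspace can be divided into $s(k)$ pieces of diameter at most $1/(8k\sqrt n)$. Let $V_j$ consist of the vertices whose row projects into the $j$-th piece. If $v,v'\in V_j$, their rows in $P^2$ are within distance $1/(4k\sqrt n)$. By the Cauchy--Schwarz inequality,
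$$|P^3(v,u)-P^3(v',u)|\leq\frac1{4n}\qquad\text{for all }u\in V.$$
Choose $v_j\in V_j$ (any vertex, if $V_j$ is empty) and set $C_j=\{u:P^3(v_j,u)\geq\frac1{2n}\}$. The numbers $P^3(v_j,u)$ add up to $1$ and are at most $k/n$, so $|C_j|\geq\frac n{2k}$.
\end{proof}

\subsection{Absorbing the Remaining Vertices}
Let $H_1,\ldots,H_k$ be $k$-uniform hypergraphs on $V$ with the exchange property. Suppose that, for some set $X$ of at most $k^2$ vertices, they all have the same family $H^\circ$ of edges disjoint from $X$. Proposition \ref{cores} applied to $H_i$ gives sets $V_{(i,j)}$ and $C_{(i,j)}$, and we call the $ks$ pairs $(i,j)$ {\em labels}. A set $\tau$ of $k$ labels is {\em $\beta$-dense} if independent uniformly random vertices, one from each $C_u$ with $u\in\tau$, form an edge of $H^\circ$ with probability at least $\beta$.

\begin{prop}\label{absorb}
Given $k$ and $\beta>0$, the following holds for all large $n$. Let $\lambda$ assign to each $v\in V$ a label such that $v\in V_{\lambda(v)}$. Call a subset of $V$ good if $\lambda$ maps it bijectively onto a $\beta$-dense set. If $V$ has a partition into good sets, then $H=H_1\cup\cdots\cup H_k$ has a perfect matching.
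\end{prop}
\begin{proof}
We write $\nu_i=\nu_{H_i}$. Implied constants depend only on $k$ and $\beta$.

\medskip
STEP 1. {\em A random exchange.}

Let $A$ be a good set. From each $v\in A$, with $\lambda(v)=(i,j)$, run three steps of the walk of $H_i$, all choices being independent. We say that the experiment {\em succeeds} if the $k$ endpoints form an edge of $H^\circ$ and the $3k$ tiles picked are pairwise disjoint and disjoint from $A\cup X$.

By Proposition \ref{cores}, the distribution of the endpoint of the walk from $v$ is at least $\frac1{8k}$ times the uniform distribution on $C_{\lambda(v)}$. Disjointness fails with probability $O(1/n)$. So the probability of success is at least
$$\rho=\tfrac12\beta(8k)^{-k}.$$
In case of success, let $\mathrm{Out}(A)$ be the family of the $3k$ tiles. In each of them replace the released vertex by the vertex that released it, and add the edge formed by the endpoints. The resulting family $\mathrm{In}(A)$ consists of tiles of $H$. It partitions the union of $A$ and the tiles of $\mathrm{Out}(A)$, and it contains as many singletons as $\mathrm{Out}(A)$ does.

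\medskip
STEP 2. {\em The singletons have negligible weight.}

Obtain $\nu_i'$ from $\nu_i$ by breaking each edge that meets $X$ into singletons, and let $\nu$ be the average of $\nu'_1,\ldots,\nu'_k$. This is a tiling of $H^\circ$ with $\co(\nu)\leq n^{-1/2}$, and $\nu_i(E)\leq k\nu(E)$ for every tile $E$ disjoint from $X$. Breaking the edges raises the cost by $O(1/n)$, and every tiling of $H^\circ$ is a tiling of $H_i$. By convexity, the cost of $\nu$ is within $O(1/n)$ of the minimum for $H^\circ$.

Let $\mathcal A$ consist of the sets of the given partition that avoid $X$, and let $\mathcal X$ be the family of the $O(1)$ singletons not covered by $\mathcal A$. With $\delta=\rho/(6k^2)$, we define
$$\nu^*=(1-\delta)\nu+\delta\one_{\mathcal X}+\delta\sum_{A\in\mathcal A}\E\big[\one_{\mathrm{In}(A)}-\one_{\mathrm{Out}(A)}\ \big|\ \text{success}\big].$$
This function is supported on the tiles of $H^\circ$ and has total weight $1$ at each vertex. The experiments pick at most $3n$ tiles in all, and each pick equals a given tile $E$ disjoint from $X$ with probability at most $k^2\nu(E)/n$. So the weight subtracted from $E$ is at most $3k^2\delta\nu(E)/\rho=\nu(E)/2$. Hence $\nu^*$ is a tiling of $H^\circ$, and
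$$\ell(\nu^*)=(1-\delta)\ell(\nu)+O(1/n).$$

Now fix two distinct vertices. Suppose that they share a tile of $\mathrm{In}(A)$ but no tile of $\mathrm{Out}(A)$. Then either they are two endpoints, or some walk stands at one of them and next picks a tile containing the other. For each $A$ the first event has probability $O(1/n^2)$. As for the second, the expected number of walks, over all $A\in\mathcal A$, that stand at a given vertex at a given time is at most $k$, and the next tile contains the other vertex with probability at most $k/n$. Conditioning on success multiplies these bounds by at most $1/\rho$. Therefore
$$\co(\nu^*)\leq\co(\nu)+O(1/n).$$
Comparing the costs of $\nu^*$ and $\nu$, we obtain $\ell(\nu)=O(n^{-1/2})$.

\medskip
STEP 3. {\em A reservoir and an almost perfect matching.}

A {\em block} is a sequence of $3k$ independent $\nu$-random tiles. It {\em absorbs} a good set $A$ if its tiles are edges, they are pairwise disjoint and disjoint from $A$, and their union with $A$ has a perfect matching in $H$. A tile disjoint from $X$ is at least $k^{-2}$ times as likely under $\nu$ as under any $\nu_i$. By Step 2, a block contains a singleton with probability $o(1)$. So, by Step 1, it absorbs any given good set with probability at least $\rho'=\frac12\rho k^{-6k}$.

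Let $\gamma>0$ be a constant that is small in terms of $k$ and $\beta$. Choose $b=\lfloor\gamma n\rfloor$ independent blocks, and let $U$ be the set of vertices lying in none of their tiles. A block is {\em spoiled} if one of its tiles is a singleton or meets another chosen tile. We claim that, with positive probability, the following all hold:
\begin{itemize}
\item[(a)] every good set is absorbed by at least $\rho'b/2$ blocks;
\item[(b)] there are $O(\gamma^2n)$ spoiled blocks;
\item[(c)] some matching of $H^\circ$ inside $U$ covers all but $o(n)$ vertices of $U$.
\end{itemize}
By Chernoff's bound, (a) holds with probability $1-o(1)$. The expected number of spoiled blocks is at most $(3kb)^2k^2/n+o(n)$, so by Markov's inequality (b) holds with probability at least $\frac12$.

For (c), let $W$ be the total weight of $\nu$ and set $q=\exp(-3kb/W)$, which is bounded away from $0$. Since $\co(\nu)=o(1)$, a $\nu$-random tile meets a given set $B$ of at most $2k$ vertices with probability $(|B|-o(1))/W$. Thus $B\subseteq U$ with probability $q^{|B|}+o(1)$. Give each edge $E\subseteq U$ the weight $q^{1-k}\nu(E)$, and let $Y_v$ be the resulting total weight at $v$. Set $y_v=1-\nu(\{v\})$. The pairs of edges through $v$ that share a further vertex have total product weight at most $k\co(\nu)$, so, uniformly in $v$,
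$$\E(Y_v)=qy_v+o(1)\qquad\text{and}\qquad\E(Y_v^2)=qy_v^2+o(1).$$
As $Y_v=0$ when $v\notin U$, it follows that
$$\sum_{v\in V}\E\big(Y_v-\one_U(v)\big)^2=q\sum_{v\in V}(1-y_v)^2+o(n)=o(n).$$
Hence $\sum_v|Y_v-\one_U(v)|=o(n)$ with probability $1-o(1)$. In that case, lowering the weights at the vertices with $Y_v>1$ leaves total weight $|U|/k-o(n)$, and Theorem \ref{nibble} gives (c).

Fix an outcome satisfying (a), (b) and (c). Let $M$ consist of the matching in (c) and the tiles of the unspoiled blocks. The set $L$ of vertices not covered by $M$ has size $O(\gamma^2n)$.

\medskip
STEP 4. {\em Completing the matching.}

Consider the following equation between multisets of labels:
$$\sum_u x_u\,e_u+\sum_{\mathbf t} x'_{\mathbf t}\,\mathbf t=\sum_\tau x''_\tau\,\one_\tau .$$
Here $u$ ranges over the labels, $\mathbf t$ over the multisets of $k$ labels and $\tau$ over the $\beta$-dense sets, and the unknowns are nonnegative integers. By Gordan's lemma its solutions form a finitely generated monoid. Only finitely many such equations exist for a given $k$, so every solution is a sum of solutions with entries $O(1)$.

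We get a solution by counting, according to their labels, the vertices of $L$, the edges of $M$ and the sets of the given partition. Decompose it as above and keep only the summands in which some $x_u$ is nonzero. There are at most $|L|$ of them. Their sum shows that we can delete $O(|L|)$ edges from $M$ in such a way that the uncovered vertices split into $O(|L|)$ good sets.

By (a) and (b), each of these $O(\gamma^2n)$ sets is absorbed by at least $\rho'b/2-O(\gamma^2n)$ unspoiled blocks whose tiles are all still in $M$. Since $\gamma$ is small, we can greedily assign a different such block to each set. Absorbing every set into its block gives a perfect matching of $H$.
\end{proof}

\subsection{Choosing the Labels at Random}
It remains to put the two sections together.

\begin{mainthm}
For every $d\geq1$ there is an integer $r_0(d)$ such that, if $r\geq r_0(d)$, every continuous map $f:\Delta_{r(d+1)-1}\to\R^d$ has an $r$-fold Tverberg point.
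\end{mainthm}
\begin{proof}
Let $V$ be the vertex set of the simplex, so that $n=|V|=kr$. By compactness, the maps with an $r$-fold Tverberg point form a closed set. So we may assume that $f$ is piecewise linear and in general position (see Section 2 of \cite{SZ}). Call a face {\em thin} if it has at most $d$ vertices. Then the images of thin faces have measure zero, and no point lies in the images of $k$ pairwise disjoint thin faces.

We view $\R^d$ inside $S^d=\R^d\cup\{\infty\}$ and choose a triangulation $T$ of $S^d$ such that:
\begin{itemize}
\item[(i)] each $d$-simplex meets at most $\kappa$ others, where $\kappa$ depends only on $d$;
\item[(ii)] no vertex of $T$ lies in the image of a thin face;
\item[(iii)] if the images of some faces all meet one simplex of $T$, then they have a common point;
\item[(iv)] the simplices containing $\infty$ miss the convex hull of the image of $f$.
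\end{itemize}
To obtain it, cut the boundary of a $(d+1)$-cube into equal small cubes, subdivide barycentrically, project onto the sphere and apply a generic rotation. Properties (iii) and (iv) hold by compactness once the cubes are small enough.

For a vertex $x$ of $T$, let $H_x$ be the family of $k$-subsets of $V$ whose boundary, mapped by $f$, has odd winding number around $x$ (all winding numbers around $\infty$ being $0$). The image of each member of $H_x$ contains $x$. The boundaries of the facets of a $(k+1)$-set add up to zero modulo $2$, so every $(k+1)$-set contains an even number of members of $H_x$. In particular, $H_x$ has the exchange property.

Let $\sigma$ be a $d$-simplex of $T$. Take a maximal family of pairwise disjoint thin faces whose images meet $\sigma$, and let $X_\sigma$ be its union. By (iii) this family has at most $d$ members, so $|X_\sigma|\leq d^2$. The image of any thin face disjoint from $X_\sigma$ misses $\sigma$. Hence the $k$ hypergraphs $H_x$, for $x$ a vertex of $\sigma$, have the same family $H_\sigma^\circ$ of edges disjoint from $X_\sigma$.

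\medskip
We apply Proposition \ref{cores} to each $H_x$, obtaining sets $V_{(x,j)}$ and $C_{(x,j)}$ for $1\leq j\leq s$. Let $\Lambda$ be the set of all labels $(x,j)$, and let $S_\sigma$ be the set of the $ks$ labels such that $x$ is a vertex of $\sigma$. For each $u\in\Lambda$ choose $w(u)\in C_u$ uniformly and independently at random. Set
$$\beta=\frac{2^{-ks}}{6(\kappa+1)},$$
which depends only on $d$. Call $\sigma$ {\em bad} if $w(S_\sigma)$ meets $X_\sigma$, or if $w(\tau)\in H_\sigma^\circ$ for some $k$-set $\tau\subseteq S_\sigma$ that is not $\beta$-dense with respect to $H^\circ_\sigma$. By the definition of density, for large $n$ we have
$$\mathbb P(\sigma\text{ is bad})\leq O(1/n)+2^{ks}\beta\leq\frac1{3(\kappa+1)}.$$
By (i) and Theorem \ref{LLL}, we can fix $w$ so that no simplex is bad.

Let $K$ be the complex on $\Lambda$ whose faces are the subsets of the sets $S_\sigma$. Declare a $k$-element face $\tau\subseteq S_\sigma$ odd if $w(\tau)\in H_\sigma^\circ$. This is equivalent to $w(\tau)\in H_x$ for any $x$ occurring in a label of $\tau$, so it does not depend on $\sigma$. The odd faces form a cocycle $\Phi$. Indeed, if $w$ is injective on a $(k+1)$-element face, this follows from the parity property of $H_x$. If it is not, then $w$ is injective either on no facet or on exactly two facets, which have the same image.

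\medskip
Define $\mu:S^d\to K$ to be affine on each simplex of $T$, with
$$\mu(x)=\frac1n\sum_{j=1}^s|V_{(x,j)}|\,e_{(x,j)}$$
at each vertex $x$. We claim that $\Phi(\mu)=1$.

The map $\mu$ is linearly homotopic to the simplicial map $\mu_1$ that sends $x$ to $(x,1)$. Regard $w$ as a simplicial map from $K$ to the simplex on $V$, and set $h=f\circ w\circ\mu_1$. This map from $S^d$ to itself misses $\infty$, so its Lefschetz number is $1$. For each $d$-simplex $\sigma$, the set $h(\partial\sigma)$ lies in images of thin faces disjoint from $X_\sigma$, and so it misses $\sigma$. Thus the fixed point index of $h$ in $\sigma$ is defined, and these indices add up to $1$.

If $\infty\in\sigma$, then by (iv) the index is $0$ and $\mu_1(\sigma)$ is not odd. Otherwise the index is the degree of $y\mapsto y-h(y)$ on $\partial\sigma$. Contracting the first term, inside $\sigma$, to a vertex $x$ of $\sigma$, we see that up to sign it is the winding number of $h|_{\partial\sigma}$ around $x$. This number is zero if $w$ is not injective on $\mu_1(\sigma)$, since then all of $h(\sigma)$ misses $x$. In every case, the index is odd exactly when $\mu_1(\sigma)$ is an odd face. Hence $\Phi(\mu)=\Phi(\mu_1)=1$.

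\medskip
Now Proposition \ref{crossing}, with $t=ks$, gives a point $y$ and $c$-connected weights with $k\mu(y)=\sum a_\tau\one_\tau$, where $c$ depends only on $d$. Let $\sigma$ be a $d$-simplex containing $y$, and let $\theta_x$ be the barycentric coordinates of $y$ in $\sigma$. For $v\in V$ and $(x,j)\in S_\sigma$, set $p_v(x,j)=\theta_x$ if $v\in V_{(x,j)}$, and $p_v(x,j)=0$ otherwise. These are probability vectors on $S_\sigma$, and
$$\sum_{v\in V}p_v=n\mu(y)=r\sum_\tau a_\tau\one_\tau .$$
By Proposition \ref{rounding}, there are a map $\lambda:V\to S_\sigma$ with $v\in V_{\lambda(v)}$ and a partition of $V$ into sets that $\lambda$ maps bijectively onto odd faces. Since $\sigma$ is not bad, these faces are $\beta$-dense. So, by Proposition \ref{absorb}, the union of the hypergraphs $H_x$ over the vertices $x$ of $\sigma$ has a perfect matching. Every lower bound on $r$ used along the way depends only on $d$.

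This matching consists of $r$ pairwise disjoint faces, and the image of each of them contains a vertex of $\sigma$. By (iii), their images have a common point.
\end{proof}

\begin{rem}
The size of $r$ is used in an essential way twice. In Proposition \ref{rounding}, the faces of $\mathcal R$ must be used often enough to correct the rounding errors. In Proposition \ref{absorb}, the reservoir must be larger than the set that it absorbs. For this reason the argument gives nothing when $r$ is fixed and $d$ grows, which is the range of the constructions in \cite{AKS}.
\end{rem}

\end{document}
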